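\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\ii}{\mathrm i}

\title[Maximal entropy measures of typical diffeomorphisms]{Maximal entropy measures of typical smooth diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a typical $C^\infty$ diffeomorphism of a closed manifold, of any dimension, either has zero topological entropy or is strongly positively recurrent. In the second case it has finitely many ergodic measures of maximal entropy, all hyperbolic and exponentially mixing up to a period. Typical means almost every perturbation of any given diffeomorphism, in an explicit random model. In particular, the conclusion holds on a $C^\infty$ dense set. No partial hyperbolicity or domination is assumed.

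It follows that the entropy of a $C^\infty$ generic diffeomorphism is the supremum of the entropies of its horseshoes.
\end{abstract}

\maketitle

\section{Introduction}

The topological entropy $h(g)$ of a diffeomorphism $g$ of a closed manifold is the supremum of the entropies $h_\mu(g)$ of its invariant probability measures. The measures that attain it are called \emph{maximal}. They exist whenever $g$ is $C^\infty$, by a theorem of Newhouse \cite{Ne}. Three questions follow. Are the ergodic ones finite in number? Are they \emph{hyperbolic}, that is, free of zero Lyapunov exponents? How fast do they mix?

The answers are classical for uniformly hyperbolic systems \cite{Bo}. Buzzi, Crovisier and Sarig \cite{BCS1,BCS2} obtained them for every $C^\infty$ surface diffeomorphism with positive entropy. Nothing so general is true in higher dimension: the product of an Anosov diffeomorphism by the identity of the circle has uncountably many ergodic maximal measures, none of them hyperbolic.

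One expects such examples to be exceptional. This is known within certain classes of partially hyperbolic diffeomorphisms. When the center foliation is a circle bundle it was proved in \cite{HHTU}, and Ures, Viana and Yang \cite{UVY} went on to count the maximal measures and to describe how they vary. See \cite{BFT,CP} for perturbations of time-one maps of Anosov flows, and \cite{MPP} for further classes whose center splits into line bundles. These works exclude zero exponents either by an entropy hypothesis or by the invariance principle \cite{AV}, which relies on a center foliation and its holonomies.

In the present paper we remove all such hypotheses. Let $M$ be a closed manifold of dimension $d\ge2$, and give $\Diff^\infty(M)$ the $C^\infty$ topology. An ergodic measure is \emph{exponentially mixing up to a period} if, for some $p\ge1$, its ergodic components under $g^p$ have exponential decay of correlations for H\"older observables.

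\begin{main}\label{main.dense}
There is a dense subset of $\Diff^\infty(M)$ such that every $g$ in it satisfies one of the following:
\begin{itemize}
\item[(a)] $h(g)=0$;
\item[(b)] $g$ has finitely many ergodic maximal measures, and each of them is hyperbolic and exponentially mixing up to a period.
\end{itemize}
In particular, (b) holds for a $C^\infty$ dense set of partially hyperbolic diffeomorphisms, whatever the dimension of the center bundle.
\end{main}

Smooth diffeomorphisms are dense in $\Diff^r(M)$, so this set is also $C^r$ dense for every finite $r$. We show that it has full probability for a random perturbation of any diffeomorphism. We do not prove that it is open or residual. The next consequence does hold on a residual set. By a \emph{horseshoe} we mean a transitive, locally maximal hyperbolic set.

\begin{main}\label{main.generic}
For every $g$ in a residual subset of $\Diff^\infty(M)$, either $h(g)=0$ or $h(g)$ is the supremum of the entropies of the horseshoes of $g$. In the second case $g$ has transverse homoclinic points, and
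$$
\limsup_n \frac1n\log\#\{\text{hyperbolic fixed points of } g^n\}\ge h(g).
$$
\end{main}

Thus every diffeomorphism is $C^\infty$ approximated by diffeomorphisms with zero entropy or with a horseshoe. On surfaces this follows from Katok \cite{Ka}, and in the $C^1$ topology from Crovisier \cite{Cr}.

Both theorems are consequences of the almost sure statements of the next section.

\section{Statement of results}\label{s.results}

\subsection{Objects}

We embed $M$ in some $\RR^D$ and use the induced metric.

Given $g\in\Diff^\infty(M)$, $K\ge1$ and $0<\varepsilon<\chi$, the \emph{Pesin block} $\Lambda(K,\chi,\varepsilon)$ is the compact set of points $x$ that admit a splitting $T_xM=E^s\oplus E^u$ whose iterates $E^s_n=Dg^nE^s$ and $E^u_n=Dg^nE^u$ satisfy
$$
\max\big\{\|Dg^m|_{E^s_n}\|,\ \|Dg^{-m}|_{E^u_n}\|\big\}\le Ke^{-\chi m+\varepsilon|n|}
\quad\text{for } n\in\ZZ,\ m\ge0.
$$
Following \cite{BCS2}, $g$ is \emph{strongly positively recurrent} if there is $\chi>0$ such that, for every $\varepsilon\in(0,\chi)$, there are $K\ge 1$, $h_0<h(g)$ and $\tau>0$ with
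$$
\mu\big(\Lambda(K,\chi,\varepsilon)\big)>\tau \quad\text{for every ergodic $\mu$ with } h_\mu(g)>h_0 .
$$

\begin{proposition}[\cite{BCS2}]\label{p.BCS}
A strongly positively recurrent $C^\infty$ diffeomorphism has finitely many ergodic maximal measures. Each of them is hyperbolic and exponentially mixing up to a period.
\end{proposition}

Next we describe the random perturbations. Let $\pi$ be the nearest point projection from a tubular neighborhood onto $M$. Fix a $C^\infty$ function $\beta$ supported in $(-2,2)^D$ and equal to $1$ on $[-1,1]^D$. Let $\omega=(\omega_{j,v})$, with $j\ge j_0$ and $v\in\ZZ^D$, be independent random affine maps of $\RR^D$, whose common law has a compactly supported $C^\infty$ density. We call $\omega_{j,v}$ a \emph{variable of level $j$}. Put
$$
N_j=2^j,\qquad \rho_j=\exp(-N_j^{1/4}),\qquad \epsilon_j=\exp(-N_j^{1/2}).
$$
For $f\in\Diff^\infty(M)$ define $f_\omega=\pi\circ(f+X_\omega)$, where
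$$
X_\omega(x)=\sum_{j\ge j_0}\epsilon_j\sum_{v\in\ZZ^D}\beta\Big(\frac{x}{\rho_j}-v\Big)\,\omega_{j,v}\Big(\frac{x}{\rho_j}-v\Big).
$$
The term of level $j$ has $C^r$ norm at most $C_r\epsilon_j\rho_j^{-r}$. So, if $j_0$ is large, the maps $f_\omega$ form a compact subset of $\Diff^\infty(M)$, which shrinks to $f$ as $j_0\to\infty$. We always take $j_0$ large. The parameter $\omega$ is drawn only once, and we study the iterates of the single diffeomorphism $f_\omega$.

Finally, let $F$ be the bundle of complete flags $z=(x,V_1\subset\dots\subset V_d)$ in $TM$. Let $dz$ be the probability measure on $F$ that projects to the normalized volume $dx$ and is orthogonally invariant on the fibers. A diffeomorphism $g$ induces a map $\hat g$ on $F$. Write $J_k(g,z)=|\det Dg|_{V_k}|$, with $J_0=1$. For $0\le k<d$ and $t\in\CC$ define
\begin{align*}
Z_n(k,t)&=\int_F J_k(g^n,z)^{1-t}J_{k+1}(g^n,z)^{t}\,dz,\\
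P_g(k,t)&=\limsup_n\frac1n\log|Z_n(k,t)|.
\end{align*}
For $t\in[0,1]$ we think of $P_g(k,t)$ as the volume growth of $g$ in dimension $k+t$. It never exceeds $h(g)$, as we recall in Section~\ref{ss.upper}.

\subsection{Main results}

The first result says that, typically, volume growth does not reach the entropy in any fractional dimension.

\begin{main}\label{main.gap}
Let $f\in\Diff^\infty(M)$. For almost every $\omega$, if $g=f_\omega$ has positive entropy then
$$
P_g(k,t)<h(g)\quad\text{for all } 0\le k<d \text{ and } 0<t<1.
$$
\end{main}

\begin{main}\label{main.SPR}
Let $f\in\Diff^\infty(M)$. For almost every $\omega$, if $f_\omega$ has positive entropy then it is strongly positively recurrent.
\end{main}

Theorem~\ref{main.gap} plays the role that the invariance principle has in \cite{HHTU,UVY}. To see why, consider the product of a linear Anosov map with $k$ unstable directions by the identity of the circle. The neutral direction changes no volume, and so $P_g(k,t)=h(g)$ for every $t\in[0,1]$. This flat piece is what the theorem rules out.

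The proofs go as follows. We write $Z_n(k,t)$ in terms of a transfer operator $T$. Averaging $T$ over the variables of one level gives a smoothing operator $\bar T$. A long product containing many factors $T-\bar T$ is exponentially smaller than $e^{nh(g)}$. Indeed, a pair of orbits contributes to its second moment only if the orbits nearly repeat themselves many times, and repetitions cost entropy. Consequently, a long product of transfer operators can be cut near the middle at a subexponential price, and an induction over the levels reduces it to products of bounded length.

For $t=\ii\xi$ with $\xi$ large, the averaged operator almost vanishes, and we get $P_g(k,\ii\xi)<h(g)$. The maximum principle in the strip $0\le\operatorname{Re}t\le1$ transfers this gap to real $t$. The same cutting argument then shows that orbits which are often non-hyperbolic carry less than full entropy.

Several ingredients are borrowed. The link between entropy and volume growth comes from \cite{Yo,Ne,Ko}. Perturbing independently at the non-recurrent points of an orbit is an idea from Kaloshin and Hunt \cite{KH} and Tsujii \cite{Ts}. The second moment computation is a form of the diagonal approximation for transfer operators, see \cite{FW}. Strict convexity of moment exponents is a classical route to non-zero exponents for random maps \cite{Ba}, and our use of the strip recalls Kunze and Stein \cite{KS}. Strong positive recurrence and its consequences are due to \cite{BCS2}.

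\section{Preliminaries}

\subsection{Upper bounds for volume growth}\label{ss.upper}

For a linear map $A$ write $\|\wedge A\|=\max_{0\le k\le d}\|\wedge^kA\|$. For a sequence of diffeomorphisms $(g_m)_{m\ge0}$ write $g^{(m)}=g_{m-1}\circ\dots\circ g_0$. We use Yomdin's local volume bound in the following form.

\begin{proposition}[\cite{Yo,Gr,Ko}]\label{p.Yomdin}
Given $g\in\Diff^\infty(M)$ and $\gamma>0$, there are a neighborhood $\cV$ of $g$ and $\delta,C>0$ with the following property. If $(g_m)$ is a sequence in $\cV$ and $B\subset M$ is a Borel set with $\diam g^{(m)}(B)\le3\delta$ for $0\le m<n$, then
$$
\int_B\|\wedge Dg^{(n)}\|\,dx\le Ce^{\gamma n}.
$$
\end{proposition}

Yomdin's theorem bounds by $Ce^{\gamma n}$ the volume of $g^{(n)}(B\cap\Delta)$, for an affine disk $\Delta$ of any dimension in a chart. Its proof applies one reparametrization lemma to successive blocks of a fixed number of maps, and uses only a bound on their $C^r$ norms for some finite $r$. So it applies to sequences as well as to iterates. Integrating over all affine disks gives the statement above, as in \cite{Ko}.

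Covering $M$ by Bowen balls, one gets Kozlovski's inequality
\begin{equation}\label{eq.Kozlovski}
\limsup_n\frac1n\log\int\|\wedge Dg^n\|\,dx\le h(g).
\end{equation}
Note also that
\begin{equation}\label{eq.strip}
|Z_n(k,t)|\le\int\|\wedge Dg^n\|\,dx\quad\text{whenever } 0\le\operatorname{Re}t\le1.
\end{equation}

Let $H>0$. We call an open set $\cV\subset\Diff^\infty(M)$ \emph{$H$-tame} if there are $\delta,C>0$ such that, for every sequence $(g_m)$ in $\cV$ and every $n\ge1$:
\begin{itemize}
\item[(T1)] $M$ is covered by at most $Ce^{1.01Hn}$ sets $B$ such that $\diam g^{(m)}(B)\le\delta$ for $0\le m<n$;
\item[(T2)] the conclusion of Proposition~\ref{p.Yomdin} holds with $\gamma=0.01H$.
\end{itemize}

\begin{lemma}\label{l.tame}
If $h(g)<1.01H$ then every small enough neighborhood of $g$ is $H$-tame.
\end{lemma}

\begin{proof}
Take $\delta$ from Proposition~\ref{p.Yomdin}. For some $p\ge 1$, the manifold is covered by at most $e^{1.01Hp}$ sets whose images under $g^m$, $0\le m<p$, have diameter at most $\delta/2$. For sequences $C^0$ close to $g$, these diameters are at most $\delta$. To get (T1), record which of the sets the orbit visits at the times $0,p,2p,\dots$
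\end{proof}

\subsection{A lower bound for volume growth}

The following is a form of the large deviations lower bound of \cite{Y,DWY}. We denote by $\lambda^+(\nu)$ the sum of the positive Lyapunov exponents of $\nu$, with multiplicity.

\begin{proposition}\label{p.lower}
Let $G$ be a $C^2$ diffeomorphism of a closed manifold, $\nu$ an ergodic measure, and $W$ a positive continuous function. Then
$$
\liminf_p\frac1p\log\int\prod_{i=0}^{p-1}W\circ G^i\,d\vol\ \ge\ h_\nu(G)-\lambda^+(\nu)+\int\log W\,d\nu .
$$
\end{proposition}

\begin{proof}
For $\nu$-almost every $z$ and every $\delta>0$, the Bowen balls satisfy
$$
\liminf_p\frac1p\log\vol B_p(z,\delta)\ge-\lambda^+(\nu),
$$
see \cite{DWY}. We recall the reason. Take Lyapunov charts with a small error $\gamma$ along the orbit, and in the $m$-th chart take the box of size $e^{-5\gamma(2p-m)}$. By the graph transform, each disk of the first box parallel to the unstable space has a subset of volume at least $e^{-p(\lambda^+(\nu)+O(\gamma))}$ whose iterates remain in the boxes up to time $p$. The bound follows by Fubini.

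Now fix $\gamma>0$ and take $\delta$ small. For large $p$, the points $z$ such that $\vol B_p(z,\delta)\ge e^{-p(\lambda^+(\nu)+\gamma)}$, and such that the Birkhoff average of $\log W$ is $\gamma$-close to $\int\log W\,d\nu$ throughout $B_p(z,\delta)$, form a set of measure larger than $1/2$. By Katok's entropy formula \cite{Ka}, this set contains at least $e^{p(h_\nu(G)-\gamma)}$ points whose balls $B_p(z,\delta)$ are disjoint. Integrate over these balls and let $\gamma\to0$.
\end{proof}

\subsection{Transfer operators}

From now on $f$ and $j_0$ are fixed. Choose $C_0$ such that $\|Df_\omega^{\pm1}\|\le e^{C_0}$ for all $\omega$. For $0\le k<d$ and $t\in\CC$, define an operator on bounded Borel functions on $F$ by
$$
T_{k,t}\varphi(z)=J_k(f_\omega,z)^{1-t}J_{k+1}(f_\omega,z)^t\,\varphi(\hat f_\omega z).
$$
Then $Z_n(k,t)=\int T_{k,t}^n1\,dz$. We also use the operator $A_k$ that averages a function over all flags with the same base point and the same $V_k$.

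Every operator $S$ that we meet has a \emph{kernel}. This is a finite complex measure $K$ on $F\times F$ such that $\int\psi\,S\varphi\,dz=\int\psi\otimes\varphi\,dK$. Fix an integer $s>\frac12\dim F$. We denote by $\|S\|$ the Hilbert--Schmidt norm of $S$ as an operator between the Sobolev spaces $H^s(F)$ and $H^{-s}(F)$. If $Q$ is the reproducing kernel of $H^s(F)$, which is bounded and continuous, then
\begin{equation}\label{eq.HS}
\|S\|^2=\iint Q(z_0,z_0')\,Q(z_1,z_1')\,dK(z_0,z_1)\,d\overline{K}(z_0',z_1').
\end{equation}
Consequently, with $|K|$ denoting total variation,
\begin{equation}\label{eq.mass}
\Big|\int S1\,dz\Big|\le C\|S\|\quad\text{and}\quad\|S\|\le C|K|.
\end{equation}
This norm is not submultiplicative. However, an operator $U$ whose kernel has a $C^{2s}$ density $u$ maps $H^{-s}$ to $H^s$, and so
\begin{equation}\label{eq.sandwich}
\|S_1US_2\|\le C\|u\|_{C^{2s}}\|S_1\|\,\|S_2\|.
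\end{equation}

Let $\EE_j$ denote the expectation over the variables of level $j$, all other variables being fixed.

\begin{lemma}\label{l.smooth}
Let $S=T_{k,t}$ or $S=A_{k'}T_{k,t}$, with $0\le\operatorname{Re}t\le1$. The kernel of $\EE_jS$ has a smooth density $u$, and
$$
\|u\|_{C^{2s}}\le\exp(CN_j^{1/2}),\qquad \|u\|_{C^0}\le\frac{\exp(CN_j^{1/2})}{1+|\operatorname{Im}t|},
$$
where $C$ does not depend on $j$, $t$ or $\omega$.
\end{lemma}

\begin{proof}
Every point of $M$ has a neighborhood on which $\beta(x/\rho_j-v)=1$ for some $v$. There,
$$
X_\omega(x)=Y(x)+\epsilon_j\,\omega_{j,v}(x/\rho_j-v),
$$
where $Y$ does not depend on $\omega_{j,v}$ and is bounded in every $C^r$ norm. So the jet $(X_\omega(x),DX_\omega(x))$ is an invertible affine function of $\omega_{j,v}$. The coefficients of this function and of its inverse, and their derivatives in $x$, are bounded by powers of $1/\epsilon_j$. Therefore, under $\EE_j$, the jet has a density which is jointly smooth in $x$ and in the jet, with $C^r$ norm at most $C_r\epsilon_j^{-C_r}$. Its support lies in a fixed small neighborhood of zero.

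Put $\sigma_k=\log(J_k/J_{k-1})(f_\omega,z)$ and $\sigma=(\sigma_1,\dots,\sigma_d)$. For each $z$, the pair $(\hat f_\omega z,\sigma)\in F\times\RR^d$ is a function of the jet. This function depends smoothly on $z$ and does not depend on $j$. It is a submersion, being the composition of two. The first is the map from the jet to $(f_\omega(x),Df_\omega(x))$, a submersion because $\pi$ is one. The second sends an invertible linear map to the image of the flag and the vector $\sigma$, and is a submersion by the Gram--Schmidt decomposition.

Hence $(\hat f_\omega z,\sigma)$ has a density $q(z,z',\sigma)$, supported in $\{|\sigma_k|\le C_0\}$, with $C^r$ norm at most $C_r\epsilon_j^{-C_r}$. For $S=T_{k,t}$ we have
$$
u(z,z')=\int q(z,z',\sigma)\,e^{\sigma_1+\dots+\sigma_k+t\sigma_{k+1}}\,d\sigma.
$$
This gives the first bound. One integration by parts in $\sigma_{k+1}$ gives the second. Finally, $A_{k'}$ is bounded on every space $C^r(F)$.
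\end{proof}

\section{Products of transfer operators}\label{s.products}

In this section we fix $H>0$ and an $H$-tame set $\cV$. Put $h_*=0.95H$. Choose $\kappa\in(0,1)$ and an integer $L_0\ge1$ such that
$$
\kappa C_0\le0.01H\quad\text{and}\quad \frac{\log(3L_0+1)}{L_0}\le0.01H .
$$
Constants $C$ may depend on these data, but not on $\omega$, on $j$, or on the words below.

A \emph{word} is a finite sequence $w=(S_0,\dots,S_{n-1})$ of operators, called \emph{letters}, of one of the following two kinds. Letters are regarded as functions of $\omega$.
\begin{itemize}
\item A \emph{twisted word} has all letters equal to $T_{k,\ii\xi}$, for some $0\le k<d$ and $\xi\in\RR$.
\item In a \emph{switching word}, some $1\le k<d$ is fixed and each letter is $T$ or $A_kT$, with $T\in\{T_{k,0},\,T_{k,\kappa},\,T_{k-1,1-\kappa}\}$. The positions where $A_k$ appears are the \emph{switches}. They are at least $L_0$ apart, and $T$ may differ from its previous value only at a switch.
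\end{itemize}
In both cases, the weight in each letter has modulus at most $e^{0.01H}J_k$. We write $T_w=S_0S_1\cdots S_{n-1}$. For an interval $I\subset[0,n)$ we write $T_I$ for the corresponding partial product, which is the identity if $I$ is empty.

Let $\ell_j=\lceil N_j^{1/5}\rceil$. A \emph{marking of level $j$} is a residue class of positions modulo $\ell_j$. Given one, let $R_w$ and $R_I$ be the products obtained from $T_w$ and $T_I$ by replacing each marked letter $S_m$ with $S_m-\EE_jS_m$. We say that $w$ is \emph{$j$-good} at $\omega$ if
$$
\|R_w\|\le\exp\big(N_j^{0.9}+h_*n\big)\quad\text{for every marking of level } j.
$$

The next two propositions are proved in the following two subsections. The first contains all the probabilistic arguments of the paper.

\begin{proposition}\label{p.good}
For almost every $\omega$ with $f_\omega\in\cV$, there is $j_*$ such that:
\begin{itemize}
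\item[(a)] for every $j\ge j_*$, all switching words of length at most $N_j$ are $j$-good;
\item[(b)] for every $j_1\ge j_*$ and $0\le k<d$, there is a set of numbers $\xi\ge\exp(N_{j_1}^2)$, with positive Lebesgue measure, such that for every $j\ge j_1$ the twisted words with letter $T_{k,\ii\xi}$ and length at most $N_j$ are $j$-good.
\end{itemize}
\end{proposition}

\begin{proposition}\label{p.cut}
Let $j_1\ge j_0$ and let $w$ be a word of length $n\ge N_{j_1}$. Assume that, for each $j>j_1$, its subwords of length at most $N_j$ are $j$-good. Let $b\ge0$ and $p_0,\dots,p_{n-1}\ge h_*$ be such that
$$
\log\|T_I\|\le b+\sum_{m\in I}p_m\quad\text{for every interval $I$ with } 0\le|I|\le N_{j_1}.
$$
Then
$$
\log\|T_w\|\le\sum_{m=0}^{n-1}p_m+n\Big(\frac{2b}{N_{j_1}}+CN_{j_1}^{-0.1}\Big).
$$
\end{proposition}

\subsection{Proof of Proposition~\ref{p.good}}

Let $\Omega_j$ be the set of $\omega$ such that $f_{\omega'}\in\cV$ for every $\omega'$ that agrees with $\omega$ outside level $j$. This event does not depend on the variables of level $j$. If $f_\omega\in\cV$ then $\omega\in\Omega_j$ for all large $j$.

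In the next two lemmas $j$ is large and $\omega\in\Omega_j$. We write $N=N_j$, $\rho=\rho_j$ and $\ell=\ell_j$, and we fix $n\le N$ and a marking of level $j$.

Consider two sequences $(g_m)$ and $(\tilde g_m)$ of maps of the form $f_{\omega'}$, where each $\omega'$ agrees with $\omega$ outside level $j$. For $x,\tilde x\in M$ put $x_m=g^{(m)}(x)$ and $\tilde x_m=\tilde g^{(m)}(\tilde x)$. Call the pair $(x,\tilde x)$ \emph{recurrent} if, for every marked $a<n$, the point $x_a$ is within distance $6\sqrt D\rho$ in $\RR^D$ of some $x_m$ with $m<n$ and $m\ne a$, or of some $\tilde x_m$ with $m<n$.

\begin{lemma}\label{l.count}
The integral of $\|\wedge Dg^{(n)}(x)\|\,\|\wedge D\tilde g^{(n)}(\tilde x)\|$ over the recurrent pairs is at most $\exp(CN^{0.8}\log N+1.84Hn)$.
\end{lemma}

\begin{proof}
We follow each orbit for $n+\ell$ steps. So \emph{times} range over two disjoint copies of $[0,n+\ell)$, one for each orbit, and we write $y_m$ for the point attached to a time $m$.

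Let $(x,\tilde x)$ be recurrent. For each marked $a<n$ in the first copy, choose a time $a^*\ne a$ as in the definition. Call $I_a=[a,a+\ell)$ a \emph{block} and $I_a^*=[a^*,a^*+\ell)$ its \emph{source}. The blocks are disjoint, and there are at least $n/\ell-1$ of them. All our maps are $e^{C_0}$-Lipschitz and $C\epsilon_j$-close to one another. Hence
\begin{equation}\label{eq.copy}
d(y_{a+i},y_{a^*+i})\le Ce^{C_0\ell}(\rho+\ell\epsilon_j)\le\delta/\ell\quad\text{for } 0\le i<\ell,
\end{equation}
where $\delta$ is the constant in (T1) and (T2). The last inequality holds for large $j$ because $\ell=\lceil N^{1/5}\rceil$ and $\rho=\exp(-N^{1/4})$.

Join two distinct blocks by an edge if one of them meets the source of the other. A source meets at most two blocks, so this graph has average degree at most $4$. By Tur\'an's theorem, we can select at least one fifth of the blocks in such a way that no two selected blocks are joined. Call a time \emph{free} if it is in no selected block. The free times form at most $N/\ell+3$ intervals, and their number is at most
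$$
2(n+\ell)-(n-\ell)/5\le1.8n+3\ell .
$$

Take a time in a selected block $I_a$, and translate it by the map $a+i\mapsto a^*+i$ as long as it remains in $I_a$. After at most $\ell$ steps it reaches $I_a^*\setminus I_a$, which consists of free times. So, by \eqref{eq.copy}, each $y_m$ is within distance $\delta$ of some $y_{m'}$ with $m'$ free. The time $m'$ depends only on $m$, on the selected blocks and on their sources.

Now sort the recurrent pairs into classes. We record the selected blocks and their sources. For each maximal interval of free times, we also record an element of the corresponding cover (T1) that contains the first point of that interval. The number of classes is at most
$$
(2N+1)^{N/\ell+1}\,C^{N/\ell+3}\,e^{1.01H(1.8n+3\ell)}\le\exp(CN^{0.8}\log N+1.82Hn).
$$
Two pairs in the same class are $\delta$-close at the free times, and hence $3\delta$-close at all times. So each class is contained in a product $B\times\tilde B$ of sets to which (T2) applies. Thus it contributes at most $Ce^{0.02Hn}$ to the integral.
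\end{proof}

\begin{lemma}\label{l.moment}
Every word $w$ of length $n$ satisfies
$$
\EE_j\|R_w\|^2\le\exp(CN^{0.8}\log N+1.86Hn).
$$
\end{lemma}

\begin{proof}
Partition $M$ into \emph{cells}, its intersections with the half-open cubes of the grid $\rho\ZZ^D$. For a cell $c$, let $1_c$ denote multiplication by the indicator of the flags based in $c$. A letter $S$, evaluated at a flag based at $x$, depends on $\omega$ only through the $1$-jet of $X_\omega$ at $x$. So the only variables of level $j$ on which $1_cS$ depends are those whose bump function meets $c$. Call them the variables of $c$. Two cells at distance greater than $4\sqrt D\rho$ have no variable in common. Moreover, $1_c(S-\EE_jS)$ has mean zero with respect to the variables of $c$, and $\EE_jS$ does not depend on any variable of level $j$.

Insert $\sum_c1_c$ to the left of each factor of $R_w$. This writes the kernel of $R_w$ as a sum of kernels $K_{\mathbf c}$, indexed by the itineraries $\mathbf c=(c_0,\dots,c_{n-1})$. Expand \eqref{eq.HS} as a sum over pairs $(\mathbf c,\tilde{\mathbf c})$. Suppose that for some marked $a$ the cell $c_a$ is at distance greater than $4\sqrt D\rho$ from all $c_m$ with $m\neq a$ and from all $\tilde c_m$. Then the variables of $c_a$ appear only in the factor $1_{c_a}(S_a-\EE_jS_a)$, on which the term depends linearly. So this term has expectation zero.

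We bound each remaining term by $C|K_{\mathbf c}|\,|K_{\tilde{\mathbf c}}|$. Separate every marked factor into $S_a$ and $\EE_jS_a$, and view the latter as an average over an independent copy of the variables of level $j$. This gives at most $2^{N/\ell+1}$ products for each itinerary. Each product is an average of products of letters, in which the $m$-th letter is built from some map $g_m$ as in Lemma~\ref{l.count}.

The operators $A_k$ are averages that change neither the base point nor $V_k$. So the kernel of such a product has total variation at most
$$
e^{0.01Hn}\int\|\wedge Dg^{(n)}(x)\|\,dx,
$$
where the integral is over the points $x$ whose orbit under $(g_m)$ has the given itinerary. For the pairs $(\mathbf c,\tilde{\mathbf c})$ that remain, every pair $(x,\tilde x)$ with these itineraries is recurrent. Summing over them and applying Lemma~\ref{l.count}, we get the claim.
\end{proof}

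By Markov's inequality, the probability that $\omega\in\Omega_j$ and a given word of length $n\le N_j$ is not $j$-good is at most
$$
\ell_j\exp\big(CN_j^{0.8}\log N_j-2N_j^{0.9}-0.04Hn\big).
$$
There are at most $3d(3L_0+1)^{n/L_0+1}\le Ce^{0.01Hn}$ switching words of length $n$. So, for large $j$, the probability that $\omega\in\Omega_j$ and some switching word of length at most $N_j$ is not $j$-good is less than $q_j=\exp(-N_j^{0.9})$. The Borel--Cantelli lemma gives (a).

The same bound $q_j$ holds for the twisted words with fixed $k$ and $\xi$. Say that $\xi$ \emph{fails} at $(\omega,j_1)$ if, for some $j\ge j_1$, we have $\omega\in\Omega_j$ and one of these words of length at most $N_j$ is not $j$-good. For each $\xi$ and large $j_1$, this has probability at most $2q_{j_1}$. By Fubini, the probability that more than half of the interval $[\exp(N_{j_1}^2),\exp(N_{j_1}^2)+1]$ fails is at most $4q_{j_1}$. These numbers are summable, so the Borel--Cantelli lemma gives (b). The proof of Proposition~\ref{p.good} is complete.

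\subsection{Proof of Proposition~\ref{p.cut}}

Let $e_j$ be the smallest non-negative number such that
$$
\log\|T_I\|\le e_j+\sum_{m\in I}p_m\quad\text{for every interval $I\subset[0,n)$ with } |I|\le N_j .
$$
By hypothesis, $e_{j_1}\le b$. Let $j>j_1$ and $|I|\le N_j$. Write $I=[m_0,m_2)$, and split it into $[m_0,m_1)$ and $[m_1,m_2)$, both of length at most $N_{j-1}$. Fix a marking of level $j$, and write $\bar S_a=\EE_jS_a$.

Substitute $S_a=(S_a-\bar S_a)+\bar S_a$ at the marked positions, one after the other. Do this moving away from $m_1$ on either side, and stop at the first factor $\bar S_a$. We obtain
\begin{align*}
T_{[m_0,m_1)}&=R_{[m_0,m_1)}+\sum_{a}T_{[m_0,a)}\,\bar S_a\,R_{(a,m_1)},\\
T_{[m_1,m_2)}&=R_{[m_1,m_2)}+\sum_{a'}R_{[m_1,a')}\,\bar S_{a'}\,T_{(a',m_2)},
\end{align*}
where the sums are over the marked positions of the respective intervals. Multiplying, $T_I$ is a sum of at most $(N_j+1)^2$ terms of the form
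$$
T_{[m_0,a)}\,\bar S_a\,R_{(a,a')}\,\bar S_{a'}\,T_{(a',m_2)}.
$$
In some terms the two factors on the left, or on the right, are absent, and the middle factor extends to that end of $I$.

The outer factors have length at most $N_{j-1}$, and the middle one comes from a $j$-good word. Use \eqref{eq.sandwich}, Lemma~\ref{l.smooth} and the assumption $p_m\ge h_*>0$. We find that the logarithm of the norm of each term is at most
$$
2e_{j-1}+CN_j^{1/2}+N_j^{0.9}+\sum_{m\in I}p_m .
$$
Therefore $e_j\le2e_{j-1}+CN_j^{0.9}$, that is,
$$
\frac{e_j}{N_j}\le\frac{e_{j-1}}{N_{j-1}}+CN_j^{-0.1}.
$$
Summing, $e_j/N_j\le b/N_{j_1}+CN_{j_1}^{-0.1}$ for all $j\ge j_1$. To finish, take $j$ with $n\le N_j<2n$.

\section{Proof of Theorem~\ref{main.gap}}\label{s.gap}

Fix a countable basis of the topology of $\Diff^\infty(M)$. There are countably many pairs $(H,\cV)$ where $H>0$ is rational and $\cV$ is an $H$-tame element of this basis. So, almost surely, Proposition~\ref{p.good} applies to all of them at once.

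Fix such an $\omega$, and suppose that $g=f_\omega$ has entropy $h>0$. Choose a rational $H$ with $H<h<1.01H$. By Lemma~\ref{l.tame}, there is a pair $(H,\cV)$ as above with $g\in\cV$. We keep these choices, and the notation of Section~\ref{s.products}, in this section and the next.

\begin{lemma}\label{l.imaginary}
For every $0\le k<d$ there is a set $E\subset\RR$ with positive Lebesgue measure such that $P_g(k,\ii\xi)\le0.96H$ for all $\xi\in E$.
\end{lemma}

\begin{proof}
Take $j_1$ large, let $N=N_{j_1}$, and let $E$ be the set given by Proposition~\ref{p.good}(b). Let $\xi\in E$, and let $w$ be a twisted word with letter $T_{k,\ii\xi}$ and length $n\le N$. Fix a marking of level $j_1$.

Expanding as in the previous proof, $T_w-R_w$ is a sum of at most $N$ products, each containing a factor $\EE_{j_1}T_{k,\ii\xi}$. By Lemma~\ref{l.smooth}, this factor has norm at most $\exp(CN^{1/2})/\xi$ on bounded functions. The other factors have norm at most $C$ on bounded functions. Since $\xi\ge\exp(N^2)$, it follows from \eqref{eq.mass} that $\|T_w-R_w\|\le1$. As $w$ is $j_1$-good,
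$$
\log\|T_w\|\le N^{0.9}+1+h_*n .
$$
So Proposition~\ref{p.cut} applies to all longer twisted words with this letter, with $b=N^{0.9}+1$ and $p_m=h_*$. Using \eqref{eq.mass} again, we get $P_g(k,\ii\xi)\le h_*+CN^{-0.1}$. This is at most $0.96H$ if $j_1$ is large.
\end{proof}

The functions $t\mapsto Z_n(k,t)$ are entire. Hence the functions
$$
u_n(t)=\frac1n\log|Z_n(k,t)|
$$
are subharmonic. By \eqref{eq.Kozlovski} and \eqref{eq.strip}, they satisfy $u_n\le h+o(1)$, uniformly on the strip $0\le\operatorname{Re}t\le1$.

Let $0<t<1$, and let $m_t$ be the harmonic measure of the strip seen from $t$. It is equivalent to Lebesgue measure on the two boundary lines. Since $u_n$ is bounded above on the strip, $u_n(t)\le\int u_n\,dm_t$. Fatou's lemma and Lemma~\ref{l.imaginary} give
$$
P_g(k,t)\le\int\limsup_nu_n\,dm_t\le h-(h-0.96H)\,m_t(\ii E)<h .
$$
This proves Theorem~\ref{main.gap}.

\section{Proof of Theorem~\ref{main.SPR}}

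By Theorem~\ref{main.gap} and the inequality $h_*<h$, we may fix $\chi>0$ such that
\begin{equation}\label{eq.chi}
\max\{h_*,\ P_g(k,\kappa),\ P_g(k-1,1-\kappa)\}+2\kappa\chi\le h\quad\text{for } 1\le k<d.
\end{equation}

\subsection{Finite time hyperbolicity}

Let $\Gr_k$ be the bundle of $k$-planes in $TM$. We also denote by $\hat g$ the map that $g$ induces on it. For $(x,V)\in\Gr_k$ and $L\ge1$, let
$$
u_L(x,V)=\|(Dg^L|_V)^{-1}\|,
$$
and let $s_L(x,V)$ be the norm of the map $T_xM/V\to T_{g^Lx}M/Dg^LV$ induced by $Dg^L$. Call $(x,V)$ \emph{$L$-bad} if $\max\{u_L,s_L\}>e^{-\chi L}$.

Let $\mu$ be an ergodic measure with positive entropy. For $\mu$-almost every $x$, let $V_x$ be the sum of the Oseledets spaces with non-negative exponents. Its dimension $k$ satisfies $1\le k<d$, by Ruelle's inequality for $g$ and $g^{-1}$. Denote by $\cB_L(\mu)$ the set of points $x$ such that $(x,V_x)$ is $L$-bad. We do not assume that $\mu$ is hyperbolic.

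\begin{proposition}\label{p.bad}
For every $\eta>0$ there are $L\ge1$ and $0<h_0<h$ such that $\mu(\cB_L(\mu))<\eta$ for every ergodic $\mu$ with $h_\mu(g)>h_0$.
\end{proposition}

\begin{proof}
Fix $1\le k<d$. For $L\ge L_0$, consider the operator
$$
U_L=A_kT_{k,0}^L+e^{2\kappa\chi L}\big(A_kT_{k,\kappa}^L+A_kT_{k-1,1-\kappa}^L\big).
$$
We estimate the growth of $\int U_L^p1\,dz$ from above and from below.

\emph{Upper bound.} We claim that, given $\gamma>0$, every large enough $L$ satisfies
\begin{equation}\label{eq.upper}
\limsup_p\frac1{pL}\log\int U_L^p1\,dz\le h+3\gamma .
\end{equation}
Let $T$ be one of $T_{k,0}$, $T_{k,\kappa}$, $T_{k-1,1-\kappa}$, and let $P(T)$ be the corresponding value of $P_g$. The kernel of $T^n$ is positive, and its mass is the corresponding $Z_n$. So, by \eqref{eq.mass}, there is $b\ge0$ such that
$$
\log\|T^n\|\le b+n(P(T)+\gamma)\quad\text{for all } n\ge0 .
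$$
Choose $j_1\ge j_*$ so large that the error $2b/N_{j_1}+CN_{j_1}^{-0.1}$ in Proposition~\ref{p.cut} is at most $\gamma$. Then choose $b'\ge0$ such that $\log\|T_w\|\le b'$ for all switching words of length at most $N_{j_1}$.

The operator $U_L^p$ is a sum of $3^p$ terms. Each is a coefficient times $T_w$, where $w$ is a switching word of length $pL$ with $p$ switches. If the $m$-th letter of $w$ is $T$, put $p_m=\max\{h_*,P(T)\}+\gamma$. If it is $A_kT$, put $p_m=\max\{h_*,P(T)\}+\gamma+b'$.

A subword with no switch is a power of a single $T$, and a subword with a switch is controlled by $b'$. Together with Proposition~\ref{p.good}(a), this shows that the hypotheses of Proposition~\ref{p.cut} hold when $pL\ge N_{j_1}$. By \eqref{eq.chi} and the inequality $P_g(k,0)\le h$, each term, coefficient included, has norm at most $\exp(pL(h+2\gamma)+pb')$. So \eqref{eq.upper} holds as soon as $b'+\log3\le\gamma L$.

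\emph{Lower bound.} The operator $U_L$ preserves the functions that depend only on $(x,V_k)$. It acts on them by
$$
U_L\varphi=W_L\cdot\varphi\circ\hat g^L,
$$
where $W_L$ is a positive continuous function on $\Gr_k$. To estimate $W_L$, evaluate all Jacobians at $g^L$. Then:
\begin{itemize}
\item $J_{k+1}/J_k$ is the length of the image of the unit normal to $V_k$ in $V_{k+1}$, under the map whose norm is $s_L$;
\item $J_{k-1}/J_k$ is the length of the image of the unit normal to $V_{k-1}$ in $V_k$, under the adjoint of $(Dg^L|_{V_k})^{-1}$.
\end{itemize}
The operator $A_k$ averages these normals over unit spheres. Hence there is $c>0$, depending only on $d$ and $\kappa$, such that
$$
W_L\ge J_k\big(1+c\,e^{2\kappa\chi L}(s_L^\kappa+u_L^\kappa)\big).
$$
Thus $W_L\ge J_k$ everywhere, and $W_L\ge c\,e^{\kappa\chi L}J_k$ on the $L$-bad planes. Take $L$ large enough that $c\,e^{\kappa\chi L}\ge e^{\kappa\chi L/2}$.

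Let $\mu$ be ergodic with positive entropy and $\dim V_x=k$. Let $\hat\mu$ be its lift to $\Gr_k$ by $x\mapsto(x,V_x)$. Then $\hat\mu$ is ergodic, with entropy $h_\mu(g)$. Its Lyapunov exponents are the exponents $\lambda_1\ge\dots\ge\lambda_d$ of $\mu$, together with the differences $\lambda_{i'}-\lambda_i$ for $i\le k<i'$, which are negative. Therefore
$$
\int\log J_k(g^L,\cdot)\,d\hat\mu=L(\lambda_1+\dots+\lambda_k)=L\lambda^+(\hat\mu).
$$
Each ergodic component of $\hat\mu$ under $\hat g^L$ has entropy $Lh_\mu(g)$, and its positive exponents add up to $L\lambda^+(\hat\mu)$. For one of them, the integral of $\log W_L$ is at least $\int\log W_L\,d\hat\mu$. Applying Proposition~\ref{p.lower} to this component, we get
$$
\liminf_p\frac1{pL}\log\int U_L^p1\,dz\ge h_\mu(g)+\frac{\kappa\chi}2\,\mu(\cB_L(\mu)).
$$

Comparing with \eqref{eq.upper},
$$
\mu(\cB_L(\mu))\le\frac{2}{\kappa\chi}\big(h-h_\mu(g)+3\gamma\big).
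$$
Choose $\gamma<\min\{h,\kappa\chi\eta/8\}$ and $h_0=h-\gamma$, and take $L$ large enough for all the values of $k$.
\end{proof}

\subsection{Pesin blocks}

Let $0<\varepsilon<\chi/2$. Put
$$
\varepsilon'=\min\Big\{\frac\chi{10},\frac\varepsilon6\Big\}\quad\text{and}\quad\theta=\frac{\varepsilon'}{2(C_0+\chi)} .
$$
Take $L$ and $h_0$ from Proposition~\ref{p.bad}, with $\eta=\theta/4$. Let $\mu$ be ergodic with $h_\mu(g)>h_0$. By the maximal ergodic inequality for $g^L$ and $g^{-L}$, there is a set $Y$ with $\mu(Y)\ge1/2$ such that every $x\in Y$ satisfies
\begin{equation}\label{eq.frequency}
\#\{i:\ |i|\le q,\ g^{iL}x\in\cB_L(\mu)\}\le2\theta(q+1)\quad\text{for all } q\ge0 .
\end{equation}
We are going to show that $Y\subset\Lambda(K,\chi/2,\varepsilon)$, for some $K$ that does not depend on $\mu$.

Let $x\in Y$ and $V_n=Dg^nV_x$. With respect to the splittings $V_n\oplus V_n^\perp$, write
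$$
Dg(g^nx)=\begin{pmatrix}a_n&b_n\\0&c_n\end{pmatrix}.
$$
Put $a_n^{(m)}=a_{n+m-1}\cdots a_n$ and $c_n^{(m)}=c_{n+m-1}\cdots c_n$.

The interval $[n,n+m)$ consists of intervals of the form $[iL,(i+1)L)$, and at most $2L$ other times. Each such interval contributes a factor at most $e^{-\chi L}$ to the norms of $(a_n^{(m)})^{-1}$ and $c_n^{(m)}$ if $g^{iL}x\notin\cB_L(\mu)$, and at most $e^{C_0L}$ otherwise. By \eqref{eq.frequency},
\begin{equation}\label{eq.diagonal}
\max\big\{\|(a_n^{(m)})^{-1}\|,\ \|c_n^{(m)}\|\big\}\le K_1e^{-\chi m+\varepsilon'(|n|+|n+m|)},
\end{equation}
where $K_1$ depends only on $L$, $C_0$ and $\chi$. In particular, $E^u_n=V_n$ satisfies
$$
\|Dg^{-m}|_{E^u_n}\|\le K_1e^{-(\chi-\varepsilon')m+2\varepsilon'|n|}.
$$

To construct the stable spaces, define $\Gamma_n:V_n^\perp\to V_n$ by
$$
\Gamma_n=-\sum_{m\ge0}\big(a_n^{(m+1)}\big)^{-1}\,b_{n+m}\,c_n^{(m)} .
$$
By \eqref{eq.diagonal}, the series converges and $\|\Gamma_n\|\le K_2e^{4\varepsilon'|n|}$. Moreover, $a_n\Gamma_n+b_n=\Gamma_{n+1}c_n$. So the graphs $E^s_n$ of the maps $\Gamma_n$ are complements of the $V_n$, and they are invariant under $Dg$. They satisfy
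$$
\|Dg^m|_{E^s_n}\|\le(1+\|\Gamma_{n+m}\|)\,\|c_n^{(m)}\|\le K_3e^{-(\chi-5\varepsilon')m+6\varepsilon'|n|}.
$$
The constants $K_2$ and $K_3$ depend only on $L$, $C_0$ and $\chi$. By the choice of $\varepsilon'$, it follows that $x\in\Lambda(K,\chi/2,\varepsilon)$ with $K=\max\{K_1,K_3\}$.

Thus $\mu(\Lambda(K,\chi/2,\varepsilon))\ge1/2$ for every ergodic $\mu$ with $h_\mu(g)>h_0$. Since $\chi$ does not depend on $\varepsilon$, the diffeomorphism $g$ is strongly positively recurrent. This proves Theorem~\ref{main.SPR}.

\section{Proofs of Theorems~\ref{main.dense} and~\ref{main.generic}}

We begin with Theorem~\ref{main.dense}. Given $f\in\Diff^\infty(M)$ and a neighborhood of it, take $j_0$ so large that every $f_\omega$ lies in that neighborhood. By Theorem~\ref{main.SPR} and Proposition~\ref{p.BCS}, almost every $f_\omega$ satisfies (a) or (b).

Partial hyperbolicity is an open property. If $g$ has a non-trivial uniformly expanded subbundle, then $\|\wedge Dg^n\|$ grows exponentially, uniformly on $M$, and so $h(g)>0$ by \eqref{eq.Kozlovski}. Hence (a) does not occur among partially hyperbolic diffeomorphisms. This proves Theorem~\ref{main.dense}.

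Now we deduce Theorem~\ref{main.generic}. Let $h_{hyp}(g)\le h(g)$ be the supremum of the entropies of the horseshoes of $g$, or zero if there are none. The function $h_{hyp}$ is lower semi-continuous, because horseshoes are structurally stable. The function $h$ is upper semi-continuous on $\Diff^\infty(M)$, by \cite{Yo,Ne}.

The entropy of a hyperbolic ergodic measure is approximated by the entropies of horseshoes. This is Katok's theorem \cite{Ka}; see \cite{ACW} for a proof in any dimension. So $h_{hyp}=h$ on the dense set of Theorem~\ref{main.dense}. It follows that the sets
$$
\{g\in\Diff^\infty(M):\ h(g)-h_{hyp}(g)<1/m\},\qquad m\ge1,
$$
are open and dense. Their intersection is a residual set on which $h_{hyp}=h$.

Finally, a horseshoe with positive entropy contains transverse homoclinic points, and the upper exponential growth rate of its periodic points equals its entropy \cite{Bo}. This completes the proof of Theorem~\ref{main.generic}.

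\begin{thebibliography}{99}

\bibitem{ACW} A. Avila, S. Crovisier and A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021).

\bibitem{AV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

\bibitem{Ba} P. Baxendale, \emph{Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms}, Probab. Theory Related Fields 81 (1989).

\bibitem{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{BCS1} J. Buzzi, S. Crovisier and O. Sarig, \emph{Measures of maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).

\bibitem{BCS2} J. Buzzi, S. Crovisier and O. Sarig, \emph{Strong positive recurrence and exponential mixing for diffeomorphisms}, arXiv:2501.07455.

\bibitem{BFT} J. Buzzi, T. Fisher and A. Tahzibi, \emph{A dichotomy for measures of maximal entropy near time-one maps of transitive Anosov flows}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

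\bibitem{Cr} S. Crovisier, \emph{Birth of homoclinic intersections: a model for the central dynamics of partially hyperbolic systems}, Ann. of Math. 172 (2010).

\bibitem{CP} S. Crovisier and M. Poletti, \emph{Invariance principle and non-compact center foliations}, arXiv:2210.14989.

\bibitem{DWY} M. Demers, P. Wright and L.-S. Young, \emph{Entropy, Lyapunov exponents and escape rates in open systems}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem{FW} F. Faure and T. Weich, \emph{Global normal form and asymptotic spectral gap for open partially expanding maps}, Comm. Math. Phys. 356 (2017).

\bibitem{Gr} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987).

\bibitem{KH} V. Kaloshin and B. Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. 165 (2007).

\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

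\bibitem{Ko} O. Kozlovski, \emph{An integral formula for topological entropy of $C^\infty$ maps}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem{KS} R. Kunze and E. Stein, \emph{Uniformly bounded representations and harmonic analysis of the $2\times2$ real unimodular group}, Amer. J. Math. 82 (1960).

\bibitem{MPP} J. C. Mongez, M. J. Pacifico and M. Poletti, \emph{Partially hyperbolic diffeomorphisms with a finite number of measures of maximal entropy}, arXiv:2502.17385.

\bibitem{Ne} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. 129 (1989).

\bibitem{HHTU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi and R. Ures, \emph{Maximizing measures for partially hyperbolic systems with compact center leaves}, Ergodic Theory Dynam. Systems 32 (2012).

\bibitem{Ts} M. Tsujii, \emph{Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005).

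\bibitem{UVY} R. Ures, M. Viana and J. Yang, \emph{Maximal entropy measures of diffeomorphisms of circle fiber bundles}, arXiv:1909.00219.

\bibitem{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\bibitem{Y} L.-S. Young, \emph{Some large deviation results for dynamical systems}, Trans. Amer. Math. Soc. 318 (1990).

\end{thebibliography}

\end{document}
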